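\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\ff}{\mathbf{f}}

\begin{document}
\title[Moments and ratios of $L$-functions over a fixed finite field]{Moments and ratios of $L$-functions of short interval characters over a fixed finite field}
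\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the moment conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith for the function field analogue of the Riemann zeta function on the critical line, namely the unitary family of characters of $\Fq[x]$ ramified only at infinity. We also prove the Ratios Conjecture for this family when the denominators are at any fixed distance from the critical line. The formulae contain all the swap terms and have a power-saving error. They hold over every fixed finite field, of any characteristic, whose size exceeds a constant depending only on the number of $L$-functions in the numerator. As an application we find the variance of the $k$-th divisor function in short intervals over such a field.
\end{abstract}
\maketitle

\section{Introduction}

In 2005, Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}, building on the work of Keating and Snaith \cite{KS}, gave a recipe for all the integral moments of a family of $L$-functions. Conrey, Farmer and Zirnbauer \cite{CFZ} extended it to ratios. For a unitary family the prediction has the shape of the Ratios Theorem for random unitary matrices: it is a sum of ``swap'' terms, each now multiplied by an Euler product. For matrices, the terms with at least one swap are what carries an average beyond the range of Diaconis and Shahshahani \cite{DS}. Bendel, Cahill, Conrey, Harrison Barraclough, Irfan, Snaith and Tyulenev \cite{BCC} have recently used them in this way to evaluate averages of traces.

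For $L$-functions, however, orthogonality sees only the zero-swap term. In the original case of $\zeta(\frac12+it)$, asymptotics are known only for the second and fourth moments.

Over the polynomial ring $\Fq[x]$, the role of the characters $n^{it}$ is played by the characters ramified only at infinity, which detect short intervals. Let $\langle\cdot\rangle_N$ denote the average over those whose $L$-function has $N$ zeros. The conjecture says in particular that, for fixed $q$ and $N\to\infty$,
\begin{equation}\label{eq:conj}
\big\langle |L(\tfrac12,\chi)|^{2k}\big\rangle_N=P_k(N)+O(q^{-\delta N}),
\end{equation}
where $\delta>0$ and $P_k$ is an explicit polynomial of degree $k^2$.

Katz \cite{Katz13} proved that this family follows Haar measure in the different limit $q\to\infty$ with $N$ fixed. That theorem underlies the variance computations of Keating and Rudnick \cite{KR} and of Keating, Rodgers, Roditty-Gershon and Rudnick \cite{KRRR}. For fixed $q$, the fourth moment of Dirichlet $L$-functions was found by Tamam \cite{Tam} and by Andrade and Yiasemides \cite{AY}. Over the integers, the sixth and eighth moments are known after a further average over the modulus \cite{CIS,CLMR}. The closest work to ours is by Sawin. In \cite{Saw20} he derived \eqref{eq:conj} for large $q$ from an unproved hypothesis on the vanishing of cohomology, and in \cite{Saw21} he evaluated some highly unbalanced moments unconditionally. For the symplectic family of quadratic characters, the moments for large fixed $q$ were obtained by Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} together with Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}, and the ratios by Wang \cite{Wang}. Those proofs pass to characteristic zero and use braid groups, a route that is not available for our wildly ramified characters. As far as we know, \eqref{eq:conj} has not been proved for any $k\ge3$ and any $q$.

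In this paper we prove \eqref{eq:conj} for every $k$ and every $q\ge q_0(k)$. A sum of swap terms satisfies a linear recurrence in $N$, with one characteristic root for each swap. We show that the arithmetic average satisfies the same recurrence up to a small error. The zero-swap term is then identified by orthogonality, and the others by the functional equation. To prove the recurrence, we express the average through the singular locus of a hypersurface. A typical singular point is a polynomial of degree $N$ with a swap attached to each of its roots, and the recurrence comes from letting roots move off to infinity.

Several ideas are borrowed. Singular loci were used for short interval problems by Hast and Matei \cite{HM} and by Sawin \cite{Saw21}, who also used the bounds of Katz \cite{Katz01} to pass to a fixed field. Lemma \ref{lem:C}(d) is a form of Kn\"orrer periodicity \cite{Kn}. Section \ref{sec:rec} is an algebraic version of taking the cone of stabilisation maps, as in \cite{EVW,GKRW,MPPRW}; stabilisation was realised at the boundary of a compactification in \cite{EL}. Denominators are truncated in the spirit of \cite{BFK}.

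The main results are Theorem \ref{theo:main}, for shifted moments and ratios with any number of factors; Theorem \ref{theo:central}, which is \eqref{eq:conj}; and Theorem \ref{theo:divisor}, the fixed-field form of the conjecture of \cite{KRRR} on the divisor function. Our $q_0$ is very large and our $\delta$ is very small. Since the denominators stay at a fixed distance from the critical line, we do not obtain correlations of zeros beyond the known range.

\section{Ratios Theorem and the $L$-functions of short interval characters}

For $U\in U(N)$ write $\Lambda_U(s)=\det(1-sU^\dagger)$. Fix $k,l\ge1$ and $k',l'\ge0$, and let $\bA,\bB,\bC,\bD$ be tuples of $k,l,k',l'$ complex variables. A \emph{swap} is a pair $\sigma=(S,T)$ with $S\subseteq\{1,\dots,k\}$, $T\subseteq\{1,\dots,l\}$ and $|S|=|T|$. The \emph{zero swap} is $(\varnothing,\varnothing)$. We put
\[
\kappa=k+l,\qquad r=\binom{k+l}{k},\qquad w_\sigma=\prod_{i\in S}A_i\prod_{j\in T}B_j,
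\]
so that $r$ is the number of swaps. Let $\bA^\sigma$ consist of the $A_i$ with $i\notin S$ and the $1/B_j$ with $j\in T$. Let $\bB^\sigma$ consist of the $B_j$ with $j\notin T$ and the $1/A_i$ with $i\in S$. With products running over all entries of the tuples, define
\[
Z(\bA,\bB;\bC,\bD)=\frac{\prod(1-AD)\prod(1-BC)}{\prod(1-AB)\prod(1-CD)}.
\]

\begin{theorem}[Ratios Theorem \cite{CFZ,CFS}]\label{theo:RMT}
If $N\ge k'+l'$ and all $|C|,|D|<1$, then
\[
\int_{U(N)}\frac{\prod\Lambda_U(A)\prod\Lambda_{U^\dagger}(B)}{\prod\Lambda_U(C)\prod\Lambda_{U^\dagger}(D)}\,dU=\sum_\sigma w_\sigma^N\,Z(\bA^\sigma,\bB^\sigma;\bC,\bD).
\]
\end{theorem}

We turn to the arithmetic family. Put $t=1/x$, and let $G_m$ be the group $1+t\Fq[[t]]$ modulo $1+t^{m+1}\Fq[[t]]$. A character $\chi_0$ of $G_{N+1}$ is \emph{primitive} if it does not factor through $G_N$. There are $(q-1)q^N$ of these. For monic $f\in\Fq[x]$ and real $\phi$, set
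\[
\chi(f)=\chi_0\big(f/x^{\deg f}\big)\,e^{i\phi\deg f}.
\]
The symbol $\langle\cdot\rangle_N$ is the uniform average over primitive $\chi_0$ and $\phi\in[0,2\pi]$. Equivalently, we average over primitive even Dirichlet characters modulo $t^{N+2}$ and along the critical line. For monic $F,G$, the average $\langle\chi(F)\overline{\chi}(G)\rangle_N$ is zero if the degrees differ. Otherwise
\begin{equation}\label{eq:orth}
\langle\chi(F)\overline{\chi}(G)\rangle_N=\frac{q\,\mathbf 1[F/G=1+O(x^{-N-2})]-\mathbf 1[F/G=1+O(x^{-N-1})]}{q-1}.
\end{equation}

Below, $v$ runs over monic irreducibles and $|v|=q^{\deg v}$. Define
\[
\Lambda_\chi(s)=\sum_{f\text{ monic}}\chi(f)\Big(\frac{s}{\sqrt q}\Big)^{\deg f},\qquad L(\tfrac12,\chi)=\Lambda_\chi(1).
\]
By Weil's Riemann Hypothesis, $\Lambda_\chi=\Lambda_U$ and $\Lambda_{\overline\chi}=\Lambda_{U^\dagger}$ for some $U\in U(N)$ depending on $\chi$. We study
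\[
\cR_N(\bA,\bB;\bC,\bD)=\Big\langle\frac{\prod\Lambda_\chi(A)\prod\Lambda_{\overline\chi}(B)}{\prod\Lambda_\chi(C)\prod\Lambda_{\overline\chi}(D)}\Big\rangle_N.
\]
Write $A_v=A^{\deg v}|v|^{-1/2}$, and similarly for the other variables. The arithmetic factor of \cite{CFKRS,CFZ} is
\[
\mathcal A(\bA,\bB;\bC,\bD)=\prod_v\frac{1}{Z(\bA_v,\bB_v;\bC_v,\bD_v)}\int_0^{2\pi}\frac{\prod(1-C_ve^{i\phi})\prod(1-D_ve^{-i\phi})}{\prod(1-A_ve^{i\phi})\prod(1-B_ve^{-i\phi})}\frac{d\phi}{2\pi}.
\]
If every variable has modulus at most $q^\alpha$ with $\alpha<\frac14$, then the factor at $v$ is $1+O(|v|^{4\alpha-2})$. So $\mathcal A$ is holomorphic there. Finally, set
\[
\eta=\frac1{10^4r\kappa},\qquad q_0(k,l)=(\kappa+2)^{(\kappa+2)/\eta}.
\]

\begin{theorem}\label{theo:main}
Let $q\ge q_0(k,l)$ be a prime power and let $\varepsilon>0$. There is $\delta>0$, depending only on $k,l,\varepsilon$, such that
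\[
\cR_N(\bA,\bB;\bC,\bD)=\sum_\sigma w_\sigma^N\,(Z\mathcal A)(\bA^\sigma,\bB^\sigma;\bC,\bD)+O(q^{-\delta N})
\]
uniformly for $q^{-\delta}\le|A|,|B|\le q^{\delta}$ and $|C|,|D|\le q^{-\varepsilon}$. The poles of the individual terms cancel in the sum. The implied constant depends only on $q,k,l,k',l',\varepsilon$.
\end{theorem}

The case $k'=l'=0$ is the shifted moment conjecture. We will deduce the theorem from a recurrence for the twisted moments
\[
M_N(h_1,h_2)=\Big\langle\chi(h_1)\overline\chi(h_2)\prod\Lambda_\chi(A)\prod\Lambda_{\overline\chi}(B)\Big\rangle_N,
\]
where $h_1,h_2$ are monic.

\begin{theorem}\label{theo:rec}
Let $q\ge q_0(k,l)$, let $N$ be large in terms of $k$ and $l$, and let $\deg h_1,\deg h_2\le\eta N$. Then for all $|A|,|B|\le1$,
\[
\Big|[\xi^N]\ \prod_\sigma(1-w_\sigma\xi)\sum_{n\ge0}M_n(h_1,h_2)\,\xi^n\Big|\le q^{-2\eta N}.
\]
\end{theorem}

Here $[\xi^N]$ extracts a coefficient. Sections \ref{sec:sing} to \ref{sec:rec} prove Theorem \ref{theo:rec}, and Section \ref{sec:ratios} deduces Theorem \ref{theo:main}.

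\section{The second moment and a two-term recurrence}

The case $k=l=1$ is elementary, and it shows what to look for. If $f,g$ are monic of degree $a\le N$, then both conditions in \eqref{eq:orth} force $f=g$. Hence
\[
M_N(1,1)=\sum_{a=0}^N(AB)^a,\qquad (1-\xi)(1-AB\xi)\sum_{N\ge0}M_N(1,1)\xi^N=1.
\]
The two factors belong to the zero swap and the one swap.

The same answer can be read geometrically. Let $P$ be monic of degree $N$, and let $W$ be the coefficient of $x^{-1}$ in the expansion of $Pf/g$ at infinity. We will see that the singular points of $W=0$ are the triples with $f=g$ and $f\mid P$. There are $q^N$ of these for each $a\le N$, and they account for the whole average. A simple root of $P$ is either a root of neither $f$ nor $g$, with weight $1$, or a root of both, with weight $AB$. These are the two swaps.

With more factors, a simple root can carry any swap. The difficulty lies in the multiple roots, whose contribution we will not compute. We will show that it does not affect the recurrence.

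\section{Averages of any number of $L$-functions as sums over a singular locus}\label{sec:sing}

We use $\ell$-adic sheaves with $\ell\nmid q$, and fix an identification $\Ql\cong\mathbb C$. All functors are derived, and cones are taken in the usual enhancement, so that they are functorial. Cohomology is taken over $\overline{\mathbb F}_q$. We use the standard base change, K\"unneth, trace and local acyclicity theorems \cite{SGA}, and the perverse $t$-structure \cite{BBD}. We also use Deligne's theorem that $H^i_c$ of a variety has weights at most $i$ \cite{Del}.

\subsection{A complex supported on the singularities}

Let $W$ be a function on a smooth variety $Y$, and let $\iota:H\to Y$ be its zero locus. We allow $W=0$. Define $\cC(W)$ by the triangle
\begin{equation}\label{eq:triangle}
\cC(W)\longrightarrow\iota_*\Ql\longrightarrow\iota_*\iota^!\Ql[2](1).
\end{equation}
The second map is given by the pullback under $W$ of the class of the origin in $\Aff^1$.

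\begin{lemma}\label{lem:C}\leavevmode
\begin{enumerate}
\item[(a)] Multiplying $W$ by a unit does not change $\cC(W)$. A morphism $g:Y'\to Y$ of smooth varieties gives a map $g^*\cC(W)\to\cC(W\circ g)$. These maps are compatible with composition, and are isomorphisms when $g$ is smooth.
\item[(b)] $\cC(W)$ is supported on the set $W=dW=0$.
\item[(c)] $\cC(W)[\dim Y]$ lies in ${}^pD^{\le0}$.
\item[(d)] On $Y\times\Aff^2$, the complex $\cC(W+uv)$ is supported on $Y\times\{0\}$, and there it is isomorphic to $\cC(W)[-2](-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class in \eqref{eq:triangle} is the boundary of the Kummer class of $W$ on $Y\setminus H$, so it is unchanged by units. The rest of (a) is base change for $\iota^!$. For (b), apply (a) to $W$ where it is smooth, noting that $\cC$ vanishes for the identity function on $\Aff^1$. The inclusion of $Y\setminus H$ is affine, so its direct image preserves perversity. Thus $\iota_*\iota^!\Ql[\dim Y+1]$ lies in ${}^pD^{\le0}$. So does $\iota_*\Ql[\dim Y]$, and (c) follows.

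For (d), let $g$ be a morphism of smooth varieties of relative dimension $d$. Write $\cC(g,\mathcal F)$ for the fibre of the natural map $g^*\mathcal F\to g^!\mathcal F[-2d](-d)$. It vanishes for constant $\mathcal F$. If $\mathcal F$ is the constant sheaf of a smooth divisor, it is $\cC$ of the pulled-back equation. Take $g=W\times\mathrm{id}:Y\times\Aff^1\to\Aff^2$, and let
\[
\mathrm{Bl}=\{wv_0+uv_1=0\}\subset\Aff^2\times\PP^1
\]
be the blow-up of the origin. The hypersurface $Wv_0+uv_1=0$ is singular only where $u=v_1=0$. So $\cC(g\times\mathrm{id},(\Ql)_{\mathrm{Bl}})$ is just $\cC(W+uv)$, supported on that section. By base change, its direct image along $\PP^1$ is $\cC(g,\mathcal F)$, where $\mathcal F$ is the direct image of $(\Ql)_{\mathrm{Bl}}$. Now $\mathcal F=\Ql\oplus\delta_0[-2](-1)$, where $\delta_0$ is the skyscraper at the origin, and $\cC(g,\delta_0)=\cC(W)$.
\end{proof}

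\subsection{The hypersurface}

Fix $h_1,h_2$, of degrees $d_1,d_2$. To keep our equations weighted homogeneous, we put the twists in a family
\[
h_i^{(s)}(x)=s^{d_i}h_i(x/s),\qquad s\in\Sc.
\]
Here $\Sc$ is either $\Aff^1$ or the point $\{0\}$, and we write $\nu=\dim\Sc$.

Let $X$ be the space of tuples $\ff=(f_1,\dots,f_k,g_1,\dots,g_l)$ of monic polynomials such that
\[
F=h_1^{(s)}f_1\cdots f_k\quad\text{and}\quad G=h_2^{(s)}g_1\cdots g_l
\]
have the same degree. It is a disjoint union of affine spaces, one for each choice of $a_i=\deg f_i$ and $b_j=\deg g_j$. The component has dimension $\mu=\sum a_i+\sum b_j$, and we attach to it the monomial $\prod A_i^{a_i}\prod B_j^{b_j}$. All complexes below are graded by these monomials, and traces are weighted by them.

We identify $\Aff^N$ with the monic polynomials $P$ of degree $N$. On $X\times\Aff^N\times\Sc$ define
\begin{equation}\label{eq:W}
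W=[x^{-1}]\,\frac{PF}{G},\qquad \cK_N=\cC(W)[\mu](\mu/2),
\end{equation}
where the coefficient is taken in the expansion at infinity.

\begin{lemma}\label{lem:global}\leavevmode
\begin{enumerate}
\item[(a)] The trace of Frobenius on $R\Gamma_c(\cK_N)$ is
\[
(-1)^{d_1+d_2}(1-1/q)\,q^N\sum_{s\in\Sc(\Fq)}M_N(h_1^{(s)},h_2^{(s)}).
\]
\item[(b)] $H^i_c(\cK_N)$ has weights at most $i$.
\item[(c)] $\cK_N$ is supported on the set $\Sigma$ where $F/G=1+O(x^{-N-2})$ and every $f_i$ and $g_j$ divides $P$.
\item[(d)] If $\Sigma'\subseteq\Sigma$ is closed, then $H^i_c(\Sigma',\cK_N)=0$ for $i>N+\nu+\dim\Sigma'$. In particular $H^i_c(\cK_N)=0$ for $i>2N+2\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work on one component $Y$ of $X\times\Aff^N\times\Sc$. Scaling all roots and $s$ makes $W$ homogeneous for positive weights. So $H$ contracts to a point, and $R\Gamma(H,\Ql)=\Ql$. By duality,
\[
R\Gamma_c(H,\iota^!\Ql[2](1))=\Ql[2-2\dim Y](1-\dim Y).
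\]
Now (b) follows from \eqref{eq:triangle} and Deligne's theorem. We also see that the trace on $R\Gamma_c(\cC(W))$ is $|H(\Fq)|-|Y(\Fq)|/q$.

Write $F/G=1+\sum_{i\ge1}c_ix^{-i}$ and $P=\sum P_ix^i$, so that $W=\sum_{i=0}^NP_ic_{i+1}$. The sum over $P$ of $\mathbf 1[W=0]-1/q$ vanishes unless $c_1=\dots=c_N=0$. In that case it is $q^N(\mathbf 1[c_{N+1}=0]-1/q)$. Comparison with \eqref{eq:orth} gives (a).

At a singular point, $W$ and its derivatives in $P$ vanish, so $c_1=\dots=c_{N+1}=0$. Thus $PF/G=P+O(x^{-2})$. The derivative of $W$ in $f_i$, in a direction $u$ with $\deg u<a_i$, is then $[x^{-1}](Pu/f_i)$. This vanishes for all $u$ only if $f_i\mid P$. The same holds for $g_j$, which proves (c).

Finally, $\cK_N[N+\nu]$ lies in ${}^pD^{\le0}$, and $\Sigma$ is finite over $\Aff^N\times\Sc$. This gives (d).
\end{proof}

\section{Swaps attached to simple roots}

Until Section \ref{sec:fixed}, we fix an integer $K$ with
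\begin{equation}\label{eq:K}
K\ge d_1+d_2,\qquad K\ge20r+20,\qquad N\ge100r\kappa K.
\end{equation}
A root of $P$ is \emph{free} if it is simple and is not a root of $h_1^{(s)}h_2^{(s)}$. Write $P=P_0R$, where $R$ is the monic product of the free linear factors. For any $n$, let $U_n\subset\Aff^n\times\Sc$ be the open set where $\deg P_0\le K$. Its complement has codimension at least $K/2$, because $P_0$ has at most $\frac12\deg P_0$ distinct roots that are not roots of $h_1^{(s)}h_2^{(s)}$.

The \emph{diagonal} $\Delta$ is the set where $F=G$ and every $f_i$ and $g_j$ divides $P$. At a point of $\Delta$, each free root $z$ determines a swap
\[
\big(\{i:f_i(z)=0\},\ \{j:g_j(z)=0\}\big),
\]
which we call its \emph{label}. Let $\cV_n$ be the sheaf on $\Aff^n$ whose stalk at a squarefree polynomial has as basis the labellings of its roots by swaps, and whose other stalks are zero. Thus $\cV_n$ is the sum of the direct images of $\Ql$ under the maps $(R_\sigma)\mapsto\prod R_\sigma$, restricted to squarefree products and extended by zero. A labelling is graded by the product of its $w_\sigma$.

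\subsection{Removing labelled roots}

The definitions of $W$, $\cK$ and $\Delta$ make sense on $X\times\mathcal P$ for any smooth variety $\mathcal P$ that parametrises pairs $(P,s)$, with $P$ not necessarily monic. Fix integers $n_\sigma\ge0$. Let $\Delta^\sharp$ consist of a point $(\ff^0,p)\in\Delta$ together with monic $R_\sigma$ of degrees $n_\sigma$, such that $R=\prod R_\sigma$ is squarefree, divides $P$, and is coprime to $F^0P/R$. A superscript $0$ always refers to $\ff^0$. Define $\ff$ by
\[
f_i=f_i^0\prod_{\sigma:\,i\in S}R_\sigma,\qquad g_j=g_j^0\prod_{\sigma:\,j\in T}R_\sigma,
\]
and put $m=\sum|S|\,n_\sigma$.

\begin{lemma}\label{lem:remove}
There are a smooth variety $Y^\sharp$, a map $\Delta^\sharp\to Y^\sharp$, and \'etale maps
\[
X\times\mathcal P\longleftarrow Y^\sharp\longrightarrow X\times\mathcal P\times\Aff^{2m}
\]
that send a point of $\Delta^\sharp$ to $(\ff,p)$ and to $(\ff^0,p,0)$, such that $W=W^0+\sum_{a=1}^mu_av_a$ on $Y^\sharp$. Here $u_a,v_a$ are the coordinates of $\Aff^{2m}$. Consequently the pullbacks of $\cK$ to $\Delta^\sharp$ by $(\ff,p)$ and by $(\ff^0,p)$ are isomorphic.
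\end{lemma}

\begin{proof}
Choose a bijection $S\to T$ for each swap, and order the pairs $\alpha=(\sigma,i)$ with $i\in S$. For each $\alpha$ take new monic polynomials $\varphi_\alpha,\gamma_\alpha$ of degree $n_\sigma$. Multiply $f_i^0$ by $\varphi_\alpha$, and multiply the matching $g_j^0$ by $\gamma_\alpha$. This gives a map from the space of $(\ff^0,p,\varphi,\gamma)$ to $X\times\mathcal P$. We send $\Delta^\sharp$ to that space by $\varphi_\alpha=\gamma_\alpha=R_\sigma$. At these points the map is \'etale, since the factors of each $f_i$ and each $g_j$ are coprime.

Put $u_\alpha=\varphi_\alpha-\gamma_\alpha$. Telescoping the product $\prod\varphi_\alpha/\gamma_\alpha$ gives
\[
W=W^0+\sum_\alpha v_\alpha(u_\alpha),\qquad v_\alpha(u)=[x^{-1}]\Big(\frac{u}{\gamma_\alpha}\,\frac{PF^0}{G^0}\prod_{\beta<\alpha}\frac{\varphi_\beta}{\gamma_\beta}\Big).
\]
Each $v_\alpha$ is a linear form on the polynomials of degree less than $n_\sigma$. Its coefficients are regular functions, because the denominators are monic.

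Where all $u_\beta=0$ and $F^0=G^0$, we have $v_\alpha(u)=[x^{-1}](uP/\gamma_\alpha)$. This vanishes at $\gamma_\alpha=R_\sigma$, and its derivative there in a direction $\gamma'$ is
\[
-[x^{-1}]\Big(\frac{u\gamma'}{R_\sigma}\cdot\frac P{R_\sigma}\Big).
\]
This pairing of $u$ and $\gamma'$ is perfect, since $P/R_\sigma$ is a unit modulo $R_\sigma$. So the map to $(\ff^0,p,u,v)$ is also \'etale along $\Delta^\sharp$. Let $Y^\sharp$ be the open set where both maps are \'etale. The last assertion follows from Lemma \ref{lem:C}(a) and (d), as $\mu=\mu^0+2m$.
\end{proof}

\subsection{Roots near infinity}

We identify $\PP^n$ with the nonzero polynomials of degree at most $n$ modulo scalars. A polynomial of degree $n-e$ has $e$ roots at infinity.

For $0\le e\le N/4$, let $V_e$ be the variety of triples $(P',s,R')$ such that $(P',s)\in U_{N-e}$, and $R'$ has degree at most $e$, satisfies $R'(0)=1$, and is coprime to $P'h_1^{(s)}h_2^{(s)}$. The product $P=P'R'$ defines an \'etale map $V_e\to\PP^N\times\Sc$. The points with exactly $e$ roots at infinity correspond to $R'=1$.

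Take $\mathcal P=V_e$, and let $\Delta'\subseteq\Delta$ be the part where all $f_i,g_j$ divide $P'$. It is finite over $V_e$. Let $\Psi_e$ be the direct image of $\cK|_{\Delta'}$ on $V_e$. Similarly, let $\Phi_n$ be the direct image of $\cK_n|_\Delta$ on $U_n$, so that $\Psi_0=\Phi_N$.

\begin{lemma}\label{lem:chart}\leavevmode
\begin{enumerate}
\item[(a)] On a neighbourhood of $\Delta'$, the complex $\cK$ is supported on $\Delta'$.
\item[(b)] $\Psi_e$ is universally locally acyclic relative to $R'$. Its restriction to $R'=1$ is $\Phi_{N-e}$.
\item[(c)] Where $R'$ is squarefree of degree $e$, the pullback of $\Phi_N$ is $\Psi_e\otimes\cV_e(R')$.
\item[(d)] Fix a geometric point $(P_0,s)$, where $P_0$ has no free root and $\deg P_0\le K$. Put $Q=h_1^{(s)}h_2^{(s)}P_0^\kappa$, so that $\deg Q\le2\kappa K$. On the part of $V_e$ where $P'=P_0R$, with $R$ squarefree and coprime to $Q$, we have
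\[
\Psi_e\cong\cL(RR'\bmod Q)\otimes\cV_{\deg R}(R).
\]
Here $\cL$ is a complex on the units modulo $Q$, lying in degrees at most $\kappa K+1$. Its pullbacks are unchanged if the argument is multiplied by an invertible scalar function. This restriction of $\Psi_e$ is also universally locally acyclic relative to $R'$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a point of $\Delta'$, use Lemma \ref{lem:remove} to remove all the free roots of $P'$. Then each entry of $\ff^0$ divides the non-free part of $P'$, so
\[
\deg G^0\le\kappa K<N-e.
\]
The function $W^0$ depends on $P$ only through $\overline P=P\bmod G^0$. It is therefore pulled back from the function $\overline W=[x^{-1}](\overline PF^0/G^0)$ on the affine space $\overline Y$ of triples $(\ff^0,s,\overline P)$. As $R'$ is a unit modulo $G^0$, the map $P'\mapsto\overline P$ is affine linear and surjective. Hence, \'etale locally, there is a smooth map
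\begin{equation}\label{eq:smooth}
X\times V_e\longrightarrow(\overline Y\times\Aff^{2m})\times\{R'\}
\end{equation}
under which $W$ is the pullback of $\overline W+\sum u_av_a$.

The derivatives of $\overline W$ in $\overline P$ all vanish only if $F^0=G^0$. So nearby singular points have $u=0$ and $F=G$. As in Lemma \ref{lem:global}(c), their $f_i$ and $g_j$ divide $P$. They are coprime to $R'$, so they divide $P'$. This proves (a).

By \eqref{eq:smooth}, $\cK$ is universally locally acyclic relative to $R'$ near $\Delta'$. By (a) and finiteness, the same holds for $\Psi_e$. The map to $\overline Y\times\Aff^{2m}$ remains smooth on the locus $R'=1$. So the restriction map of Lemma \ref{lem:C}(a) is an isomorphism along $\Delta'$, which proves (b).

In (c), making $P$ monic multiplies $W$ by a unit. A point of $\Delta$ is a point of $\Delta'$ together with a labelling of the roots of $R'$. Apply Lemma \ref{lem:remove} to those roots.

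In (d), apply Lemma \ref{lem:remove} to the roots of $R$. There are finitely many possible $\ff^0$, and for each of them $G^0\mid Q$. Let $\cL$ be the sum over these $\ff^0$ of the pullbacks of $\cC(\overline W)[\mu^0](\mu^0/2)$ under $\rho\mapsto(\ff^0,s,P_0\rho\bmod G^0)$. By Lemma \ref{lem:C}(c), it lies in degrees at most $\deg G^0+\nu$. Scalar invariance is Lemma \ref{lem:C}(a) on $\Gm\times\overline Y$. Finally, $\cV$ is lisse on squarefree $R$, and $(R,R')\mapsto(RR'\bmod Q,R')$ is smooth because $\deg R\ge\deg Q$.
\end{proof}

\subsection{The diagonal carries the top cohomology}

\begin{lemma}\label{lem:compare}
Let $3N/4\le n\le N$. There is a map $R\Gamma_c(U_n,\Phi_n)\to R\Gamma_c(\cK_n)$ whose cone lies in degrees at most $2n+2\nu-K/2$.
\end{lemma}

\begin{proof}
By the proof of Lemma \ref{lem:chart}(a), the part of $\Delta$ over $U_n$ meets the support of $\cK_n$ in an open subset. By Lemma \ref{lem:global}(d), it suffices to show that the rest of $\Sigma$ has dimension at most $n+\nu-K/2$. This is clear outside $U_n$.

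Consider a point over $U_n$ with $F\ne G$. Since $F/G=1+O(x^{-n-2})$, the function $F/G$ has at least $n+2$ zeros and as many poles, counted with multiplicity. At most $2\kappa K\le n$ of these lie away from the free roots. A free root accounts for at most $\kappa$. So we may choose $\lfloor n/\kappa\rfloor$ free roots $z_i$ at which $F/G$ has orders $o_i\ne0$, and then $\sum|o_i|\le n$.

Fix $s$, the other roots, and all multiplicities. Then $\prod(1-z_it)^{o_i}$ is determined modulo $t^{n+2}$. Cross-multiplying two solutions gives polynomials of degree at most $n$, so the product is determined exactly. This leaves finitely many choices for the $z_i$. Hence these points form a set of dimension at most $n+\nu-\lfloor n/\kappa\rfloor$.
\end{proof}

\section{The recurrence for twisted moments}\label{sec:rec}

We write $j$ for the inclusion of the locus with no root at infinity, in whichever space is being considered.

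\subsection{Labelled roots at infinity}

Let $E_e$ be the stalk of $j_*\cV_e$ at the point of $\PP^e$ with all roots at infinity. Let $E(\xi)=\sum_e\operatorname{tr}(\mathrm{Frob}\mid E_e)\,\xi^e$. By the K\"unneth formula, the stalk of $j_*\cV_n$ at a polynomial $R$ of degree $n-e$ is
\begin{equation}\label{eq:stalk}
(\cV_{n-e})_R\otimes E_e.
\end{equation}

For a monic polynomial $Q$, let $\PP^n_Q\subseteq\PP^n$ be the set of polynomials coprime to $Q$. If $Q\ne1$, we choose a root $\beta$ of $Q$ and normalise them by $R(\beta)=1$.

\begin{lemma}\label{lem:E}\leavevmode
\begin{enumerate}
\item[(a)] $E_e$ lies in degrees $0,\dots,e$ and has weights at most $e+2r$.
\item[(b)] Let $\cL$ be a complex in degrees at most $\lambda$ that is pulled back by $R\mapsto R\bmod Q$, and is constant if $Q=1$. Then
\[
H^i_c(\PP^n_Q,\cL\otimes j_*\cV_n)=0\qquad\text{for }\ i>\tfrac32n+\tfrac12r\deg Q+\lambda.
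\]
\item[(c)] $E(\xi)=\prod_{v\ne x}\big(1+\sum_\sigma(w_\sigma\xi)^{\deg v}\big)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the space of $n$ ordered roots, the extension by zero of $\Ql$ from the locus of distinct roots is resolved by inclusion--exclusion over the diagonals. This gives an $S_n$-equivariant filtration indexed by the set partitions of $\{1,\dots,n\}$ (see \cite{Get}). A partition with $b$ blocks contributes a constant sheaf of weight zero on its diagonal, placed in degree $n-b$. Permutations of the singleton blocks act trivially on its coefficients.

Add the labels and take $S_n$-invariants. We find that $\cV_n$ has a filtration whose pieces are direct summands of sums of complexes $\theta_*\Ql[-\sum(m_i-1)]$, where
\[
\theta:\prod_\sigma\Aff^{n_\sigma}\times\Aff^c\to\Aff^n,\qquad \theta\big((R_\sigma),(z_i)\big)=\prod_\sigma R_\sigma\prod_{i=1}^c(x-z_i)^{m_i}.
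\]
Here $m_i\ge2$, and the $R_\sigma$ are arbitrary monic polynomials that record the singleton blocks. The map $\theta$ extends to a finite map $\prod\PP^{n_\sigma}\times(\PP^1)^c\to\PP^n$, so $j_*$ can be computed on this product. On each factor, the stalk of $j_*\Ql$ along the hyperplane at infinity is $R\Gamma(\Gm,\Ql)$. For $n=e$, at most $r+e/2$ factors have positive dimension, and (a) follows.

If $Q=1$, part (b) is Artin vanishing on $\Aff^n$. Let $Q\ne1$, and take a piece in which some $n_\sigma\ge\deg Q$. Fix all the other factors, and fix $R_\sigma\bmod Q$. The fibre is an affine space on which $\cL$ is constant, and on which the coefficient of $x^{n_\sigma}$ in $R_\sigma$ is a nonconstant affine function. For the inclusion $j:\Gm\to\Aff^1$ we have
\begin{equation}\label{eq:acyclic}
R\Gamma_c(\Aff^1,j_*\Ql)=0.
\end{equation}
So the fibre has no cohomology, and the piece contributes nothing.

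In the remaining pieces, $n'=\sum n_\sigma$ is less than $r\deg Q$. A stratum on which $a$ factors lie at infinity has codimension $a$ and stalks in degrees at most $a$. These pieces therefore contribute in degrees at most
\[
2(n'+c)+\sum(m_i-1)+\lambda\le2n'+\tfrac32(n-n')+\lambda.
\]
This proves (b).

Now take $Q=x$, $\cL=\Ql$ and $n\ge1$. Every piece has $c\ge1$ or some $n_\sigma\ge1$, so it is acyclic by \eqref{eq:acyclic}. The trace formula and \eqref{eq:stalk} then give (c).
\end{proof}

We want to attach these stalks to $\Phi_N$ without letting a multiple root reach infinity. To do so we separate the roots there, using the modification of Losev and Manin \cite{LM}.

Blow up $(\PP^1)^n$ along the product of the ideals of the subvarieties $\{z_i=z_{i'}=\infty\}$, for $i<i'$. Let $\pi:\BB_n\to\PP^n$ be the quotient by $S_n$. It is proper, and is an isomorphism over $\Aff^n$. Define the open set $\BB_n^\circ\supseteq\Aff^n$ by removing the images of the closed sets
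\[
\overline{\{z_i=z_{i'}\}}\cap\{z_i=\infty\},\qquad i\ne i'.
\]
The construction involves only the roots near infinity. Over the coprime locus of $\Aff^{n-e}\times\PP^e\to\PP^n$, the spaces $\BB_n$ and $\BB_n^\circ$ therefore pull back to $\Aff^{n-e}\times\BB_e$ and $\Aff^{n-e}\times\BB_e^\circ$.

\begin{lemma}\label{lem:blow}
On $\BB_n$, the complex $j_*\cV_n$ vanishes along the closure of the non-squarefree locus. In particular, if $\BB_e^\infty$ is the part of $\BB_e^\circ$ with all roots at infinity, then $E_e=R\Gamma_c(\BB_e^\infty,j_*\cV_e)$.
\end{lemma}

\begin{proof}
By the product structure just described, we may assume that all roots are at infinity. It is enough to work with ordered roots and the extension by zero of $\Ql$. Put $t_i=1/z_i$. After reordering, the blow-up has coordinates
\[
t_1/t_2,\ \dots,\ t_{n-1}/t_n,\ t_n.
\]
Near a given point, the boundary is defined by those coordinates that vanish at the point. The diagonals through the point are defined by equations $t_i/t_{i'}=1$, which involve only the other coordinates. By the K\"unneth formula, $j_*$ commutes with extension by zero across the diagonals. The last statement is proper base change for $\pi$.
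\end{proof}

\subsection{A vanishing theorem}

Let $\Omega\subset\BB_N^\circ\times\Sc$ be the set of points that have at most $N/4$ roots at infinity and whose finite part has $\deg P_0\le K$. It is open, because roots that arrive from infinity inside $\BB_N^\circ$ are free. Its finite part is $U_N$. The stratum with exactly $e$ roots at infinity is $\Omega_e=U_{N-e}\times\BB_e^\infty$.

\begin{proposition}\label{prop:vanish}\leavevmode
\begin{enumerate}
\item[(a)] $R\Gamma_c(\Omega_e,j_*\Phi_N)\cong R\Gamma_c(U_{N-e},\Phi_{N-e})\otimes E_e$, compatibly with Frobenius.
\item[(b)] $H^i_c(\Omega,j_*\Phi_N)=0$ for $i>1.8N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $V_e\times_{\PP^e}\BB_e$ and remove the closure of the locus where $R'$ has a finite multiple root. Near $R'=1$, this is an \'etale neighbourhood of $\Omega_e$. On its finite part, $\Phi_N\cong\Psi_e\otimes\cV_e$ by Lemma \ref{lem:chart}(c). Tensoring with a universally locally acyclic complex commutes with direct images from the base \cite[Th.~finitude, App.~2.10]{SGA}. So on this neighbourhood
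\begin{equation}\label{eq:local}
j_*\Phi_N\cong\Psi_e\otimes j_*\cV_e.
\end{equation}
Restrict to $R'=1$. Lemmas \ref{lem:chart}(b) and \ref{lem:blow} then give (a).

For (b), stratify $\Omega$ by $\deg P_0$. On each stratum, $(P_0,s)$ is a morphism, because the factorisation $P=P_0R$ into coprime factors is \'etale and unique. Its target has dimension at most $K+1$. Fix a geometric fibre $\Gamma$, put $n=N-\deg P_0$, and take $Q$ and $\cL$ as in Lemma \ref{lem:chart}(d). Then $\Gamma$ is the open subset of $\BB_n^\circ$ where at most $N/4$ roots are infinite, and the finite roots are simple and are not roots of $Q$. On the finite part of $\Gamma$ we have $\Phi_N\cong\cL\otimes\cV_n$. This gives natural maps
\[
(j_*\Phi_N)|_\Gamma\longrightarrow j_*(\cL\otimes\cV_n)\longleftarrow\cL\otimes j_*\cV_n.
\]
Both are isomorphisms, as we check near each $\Omega_e$. By Lemma \ref{lem:chart}(d), the restriction of $\Psi_e$ to the fibre is $\cL\otimes\cV_{n-e}$, and it is universally locally acyclic relative to $R'$. So the middle term is locally $\cL\otimes\cV_{n-e}\otimes j_*\cV_e$. This is the left term by \eqref{eq:local}, and it is the right term because $\cV_{n-e}$ is lisse here.

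By Lemma \ref{lem:blow} and the projection formula for $\pi$, the cohomology of the fibre is now that of $\cL\otimes j_*\cV_n$ on the part of $\PP^n_Q$ with at most $N/4$ roots at infinity. Put $\lambda=\kappa K+1$. Lemma \ref{lem:E}(b) bounds the cohomology of all of $\PP^n_Q$. An omitted stratum, with $e>N/4$ roots at infinity, contributes in degrees at most $2(n-e)+e+\lambda$, by \eqref{eq:stalk} and Lemma \ref{lem:E}(a). So the cohomology of the fibre lies in degrees at most
\[
\max\big(\tfrac32N+r\kappa K,\ \tfrac74N+1\big)+\lambda.
\]
The base adds at most $2K+2$. By \eqref{eq:K}, the total is at most $1.8N$.
\end{proof}

\subsection{Separating the weights}

In the next statement $\Fq$ is replaced by its finite extensions, and we continue to write $q$ for the size of the field. The implied constant may depend on everything except the extension.

\begin{proposition}\label{prop:largeq}
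Assume \eqref{eq:K}. Every coefficient of the polynomial
\[
[\xi^N]\ E(\xi/q)\sum_{n\ge0}M_n(h_1,h_2)\,\xi^n
\]
in $\bA,\bB$ is $O(q^{-K/16})$.
\end{proposition}

\begin{proof}
Fix a monomial, and take its graded piece throughout. Put $\tau=2N+2\nu$ and
\[
\mathcal G_e=R\Gamma_c(\cK_{N-e})\otimes E_e,\qquad 0\le e\le N.
\]
Call a Frobenius eigenvalue \emph{large} if its weight is at least $\tau-K/8$.

Consider a class in $H^i(\mathcal G_e)$ whose first factor has degree $\tau-c$. Then $c\ge2e$ by Lemma \ref{lem:global}(d), and $c\ge\tau-i$. By Lemmas \ref{lem:global}(b) and \ref{lem:E}(a), its weight is at most
\[
\tau-c+e+2r\le\tau-c/2+2r.
\]
Large eigenvalues therefore occur only when
\begin{equation}\label{eq:large}
i\ge\tau-K/4-4r\qquad\text{and}\qquad e\le K/8+2r\le N/4.
\end{equation}

By \eqref{eq:K} there is an integer $i_0$ with
\[
\tau-K/2+1<i_0<\tau-K/4-4r.
\]
For $i\ge i_0$ and $e\le N/4$, Lemma \ref{lem:compare} and Proposition \ref{prop:vanish}(a) identify $H^i_c(\Omega_e,j_*\Phi_N)$ with $H^i(\mathcal G_e)$.

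Take the spectral sequence of the stratification of $\Omega$ by $e$, and keep only the generalised eigenspaces of large eigenvalues. By \eqref{eq:large}, its first page is zero in total degree $i_0$. So no differential joins the degrees above $i_0$ to those below. The abutment is zero above $i_0$, by Proposition \ref{prop:vanish}(b). Hence each large eigenvalue has alternating multiplicity zero in the degrees above $i_0$. By \eqref{eq:large}, these degrees contain all the large eigenvalues of all the $\mathcal G_e$. It follows that
\[
\sum_{e=0}^N\operatorname{tr}(\mathrm{Frob}\mid\mathcal G_e)=O(q^{N+\nu-K/16}).
\]

Now apply Lemma \ref{lem:global}(a). For $\Sc=\{0\}$ we obtain the proposition for the twists $x^{d_1},x^{d_2}$. For $s\ne0$, the substitution $t\mapsto st$ permutes the primitive characters. So for $\Sc=\Aff^1$ the sum over $s$ is
\[
(q-1)M_n(h_1,h_2)+M_n(x^{d_1},x^{d_2}).
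\]
Subtracting the first case and dividing by $q-1$ finishes the proof.
\end{proof}

\subsection{Returning to a fixed field}\label{sec:fixed}

\begin{proof}[Proof of Theorem \ref{theo:rec}]
Put $K=\lfloor N/(200r\kappa)\rfloor$. Then \eqref{eq:K} holds with $N$ replaced by any integer between $N/2$ and $N$. Let $\Xi_N$ be the polynomial in $\bA,\bB$ to be estimated. It has degree at most $N$ in each variable.

We first work over extensions, as above. Since $\prod_v(1-(z/q)^{\deg v})=1-z$, Lemma \ref{lem:E}(c) gives
\[
\prod_\sigma(1-w_\sigma\xi)=J(\xi)\,E(\xi/q),
\]
where, with $y_\sigma=w_\sigma\xi/q$,
\[
J(\xi)=\frac1{1+\sum_\sigma y_\sigma}\prod_v\Big[\Big(1+\sum_\sigma y_\sigma^{\deg v}\Big)\prod_\sigma\big(1-y_\sigma^{\deg v}\big)\Big].
\]
The factor at $v$ is $1$ plus terms of order at least $2\deg v$ in $\xi/q$. So $[\xi^e]J=O(q^{-e/2})$. The coefficients of $E(\xi/q)$ are $O(1)$, and so are those of $M_n$, by the Riemann Hypothesis. Use these bounds for $e>N/2$, and Proposition \ref{prop:largeq} for $e\le N/2$. We find that every coefficient of $\Xi_N$ is $O(q^{-K/16})$.

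Now let $q$ be the original field size again, and let $c(m)$ be one of these coefficients computed over $\mathbb F_{q^m}$. By \eqref{eq:orth}, $(q^m-1)c(m)$ is a signed sum of at most $2^{r+1}$ point counts, each multiplied by a power of $q^{m/2}$. Each count is that of a variety in $\Aff^\mu$, with $\mu\le\kappa N$, defined by at most $N+1$ equations of degree at most $\kappa$. These equations say that the top coefficients of $F-G$ vanish.

Katz \cite[Theorem 12]{Katz01} shows that a variety defined by $\rho$ equations of degree at most $d$ in $\Aff^\mu$ has total compactly supported Betti number at most $3(d+2)^{\mu+\rho}$. The trace formula therefore gives
\[
(q^m-1)c(m)=\sum_\alpha n_\alpha\alpha^m,\qquad \sum_\alpha|n_\alpha|\le3\cdot2^{r+1}(\kappa+2)^{(\kappa+1)N+1},
\]
with distinct $\alpha$ and nonzero integers $n_\alpha$. The left side is $O(q^{m(1-K/16)})$ as $m\to\infty$. So its generating function in $m$ has no pole of modulus less than $q^{K/16-1}$, and every $|\alpha|\le q^{1-K/16}$.

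Take $m=1$ and sum over the at most $(N+1)^\kappa$ monomials. For large $N$ we have $K/16\ge3\eta N$, and
\[
|\Xi_N|\le(\kappa+2)^{(\kappa+2)N}q^{-3\eta N}\le q^{-2\eta N}.\qedhere
\]
\end{proof}

\section{General averages of ratios}\label{sec:ratios}

We now prove Theorem \ref{theo:main}. From here on $q$ is fixed. Put
\[
\mathcal F(\xi)=\sum_{N\ge0}\cR_N\,\xi^N,\qquad \mathcal H(\xi)=\prod_\sigma(1-w_\sigma\xi)\,\mathcal F(\xi)=\sum_{N\ge0}\mathcal H_N\,\xi^N.
\]

\subsection{Removing the denominators}

Let $\Lambda_\chi=\Lambda_U$. The Euler product gives $|\operatorname{Tr}U^m|\le\min(N,q^{m/2})$. So for fixed $\rho<1$, uniformly in $\chi$ and in $|s|\le\rho$,
\begin{equation}\label{eq:lind}
|\log\Lambda_\chi(s)|\le\sum_{m\ge1}\frac{\rho^m}m\min(N,q^{m/2})=o(N).
\end{equation}
For $|z|=1$ we have $|1-\rho z|^2\ge\rho|1-z|^2$. Thus $|\Lambda_\chi(s)|\le\rho^{-N/2}e^{o(N)}$ for $|s|\le1$. Letting $\rho$ tend slowly to $1$ gives $|\Lambda_\chi(s)|\le e^{o(N)}$ there.

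Expand
\[
\frac1{\prod\Lambda_\chi(C)}=\sum_{h\text{ monic}}b(h)\chi(h),\qquad |b(h)|\le d_{k'}(h)\,q^{-\deg h/2},
\]
where $d_{k'}$ is the $k'$-fold divisor function. Multiply every $C$ by a common variable of modulus $q^{\varepsilon/2}$. Cauchy's estimate and \eqref{eq:lind} then show that the terms with $\deg h=d$ sum to at most $q^{-\varepsilon d/2}e^{o(N)}$. The same holds for the $D$'s.

Truncate both expansions at degree $\eta N$, in each of the averages $\cR_{N-r},\dots,\cR_N$ that make up $\mathcal H_N$. For $|A|,|B|\le1$, the error is at most $q^{-\varepsilon\eta N/2}e^{o(N)}$. Theorem \ref{theo:rec} applies to each remaining pair of twists, and their coefficients have total size at most $q^{\eta N}N^{O(1)}$. Hence
\[
\mathcal H_N\ll q^{-cN},\qquad c=\tfrac14\eta\min(1,\varepsilon).
\]

Put $\delta=c/(4\kappa)$. Since $\mathcal H_N$ is a polynomial of degree at most $N$ in each $A$ and $B$, we get $\mathcal H_N\ll q^{-3cN/4}$ for $|A|,|B|\le q^\delta$. So on this polydisc, $\mathcal H(\xi)$ is holomorphic in all its variables and bounded for $|\xi|\le q^{c/2}$.

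Suppose also that $|A|,|B|\ge q^{-\delta}$. Then the points $1/w_\sigma$ lie in $|\xi|\le q^{c/4}$. When they are distinct, moving a contour out to $|\xi|=q^{c/2}$ gives
\begin{equation}\label{eq:res}
\cR_N=\sum_\sigma c_\sigma w_\sigma^N+O(q^{-cN/2}),\qquad c_\sigma=\lim_{\xi\to1/w_\sigma}(1-w_\sigma\xi)\mathcal F(\xi).
\end{equation}
The error term is an integral over that circle. It is holomorphic in the parameters, and its bound is uniform. So the sum over $\sigma$ extends holomorphically, and \eqref{eq:res} remains valid when points coincide. It remains to identify the $c_\sigma$.

\subsection{The zero-swap term}

The coefficient of the zero swap is
\[
c_\varnothing=\frac{\mathcal H(1)}{\prod_{\sigma\ne\varnothing}(1-w_\sigma)}.
\]
This is meromorphic on the whole polydisc $|A|,|B|<q^\delta$, $|C|,|D|<q^{-\varepsilon}$. When all the variables are small, the Dirichlet series defining $\cR_N$ converge absolutely. By \eqref{eq:orth}, $\langle\chi(F)\overline\chi(G)\rangle_N$ tends to $\mathbf 1[F=G]$. So $\cR_N$ tends to the diagonal sum.

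The diagonal sum is the product over $v$ of the integrals in the definition of $\mathcal A$. Since $\prod_vZ(\bA_v,\bB_v;\bC_v,\bD_v)=Z(\bA,\bB;\bC,\bD)$, it equals $Z\mathcal A$. By Abel's theorem, $c_\varnothing=Z\mathcal A$ for small values of the variables. Analytic continuation extends this to the polydisc.

\subsection{The other swap terms}

For every $U\in U(N)$,
\[
\Lambda_U(A)\Lambda_{U^\dagger}(B)=(AB)^N\Lambda_U(1/B)\Lambda_{U^\dagger}(1/A).
\]
Apply this to the variables indexed by $S$ and $T$. We obtain
\[
\mathcal F(\xi;\bA,\bB;\bC,\bD)=\mathcal F(w_\sigma\xi;\bA^\sigma,\bB^\sigma;\bC,\bD).
\]
The swapped variables lie in the same annulus as the original ones. Hence
\[
c_\sigma=(Z\mathcal A)(\bA^\sigma,\bB^\sigma;\bC,\bD).
\]
With \eqref{eq:res}, this proves Theorem \ref{theo:main}. \qed

\section{Central moments and the divisor function in short intervals}

Take $l=k$ and no denominators. At $\bA=\bB=(1,\dots,1)$, the arithmetic factor is
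\[
a_k=\prod_v\Big(1-\frac1{|v|}\Big)^{k^2}\sum_{m\ge0}\frac{d_k(v^m)^2}{|v|^m}.
\]

\begin{theorem}\label{theo:central}
Let $k\ge1$ and $q\ge q_0(k,k)$. Then \eqref{eq:conj} holds with some $\delta=\delta(k)>0$. The polynomial $P_k$ has degree $k^2$ and leading coefficient
\[
a_k\prod_{j=0}^{k-1}\frac{j!}{(j+k)!}.
\]
\end{theorem}

For the second application, let $0\le h\le n-2$ and put $N=n-h-2$. Let $\operatorname{Var}_k(n,h)$ be the variance, over monic $f$ of degree $n$, of
\[
\sum_{\deg(g-f)\le h}d_k(g).
\]
For $k\ge2$, it is shown in \cite{KRRR} that
\begin{equation}\label{eq:gamma}
I_k(n;N):=\int_{U(N)}\big|[s^n]\Lambda_U(s)^k\big|^2\,dU=N^{k^2-1}\big(\gamma_k(n/N)+O(1/N)\big).
\end{equation}
Here $\gamma_k$ is a continuous piecewise polynomial supported on $[0,k]$ and positive inside that interval. It is also shown there that $\operatorname{Var}_k(n,h)$ is asymptotic to $q^{h+1}I_k(n;N)$ as $q\to\infty$.

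\begin{theorem}\label{theo:divisor}
Fix $k\ge2$ and $q\ge q_0(k,k)$. As $N=n-h-2\to\infty$, uniformly in $n$,
\[
\operatorname{Var}_k(n,h)=q^{h+1}N^{k^2-1}\big(a_k\gamma_k(n/N)+o(1)\big).
\]
\end{theorem}

\begin{proof}[Proof of Theorems \ref{theo:central} and \ref{theo:divisor}]
For $|\vartheta|\le\pi$ put
\[
m_N(\vartheta)=\big\langle\Lambda_\chi(e^{i\vartheta})^k\Lambda_{\overline\chi}(1)^k\big\rangle_N,
\]
and let $m_N^U(\vartheta)$ be the corresponding average over $U(N)$. In Theorems \ref{theo:RMT} and \ref{theo:main}, set
\[
A_j=e^{i\vartheta+ju},\qquad B_j=e^{ju}\qquad(1\le j\le k).
\]
The two sums over swaps are holomorphic in $u$. So we may evaluate them at $u=0$ by averaging over a circle.

For $\vartheta=0$, each term is $w_\sigma^N$ times a function of $u$ with a pole of order at most $k^2$. The constant term in $u$ is therefore a polynomial in $N$ of degree at most $k^2$. This proves \eqref{eq:conj}.

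Suppose that $N|\vartheta|\le b$ for a fixed $b$, and use the circle $|u|=(b+1)/N$. Each term is $O_b(N^{k^2})$, and each arithmetic factor is $a_k+O_b(1/N)$. Hence
\begin{equation}\label{eq:near}
m_N(\vartheta)=a_k\,m_N^U(\vartheta)+O_b(N^{k^2-1}),\qquad m_N^U(\vartheta)\ll_bN^{k^2}.
\end{equation}
Keating and Snaith \cite{KS} showed that $m_N^U(0)\sim N^{k^2}\prod_{j<k}j!/(j+k)!$. This completes the proof of Theorem \ref{theo:central}.

Now suppose that $N|\vartheta|\ge1$, and use the circle $|u|=1/(4kN)$. For a swap with $|S|=m$, the denominator of $Z$ has $2m(k-m)$ factors of size $\asymp1/N$. Its other $m^2+(k-m)^2\ge k^2/2$ factors have size $\gg|\vartheta|$. Thus
\[
|m_N(\vartheta)|+|m_N^U(\vartheta)|\ll N^{k^2}(N|\vartheta|)^{-k^2/2}.
\]
For $k\ge2$, this and \eqref{eq:near} give $\int|m_N-a_km_N^U|\,d\vartheta=o(N^{k^2-1})$. Taking the $n$-th Fourier coefficient, we get
\begin{equation}\label{eq:coef}
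\big\langle\big|[s^n]\Lambda_\chi(s)^k\big|^2\big\rangle_N=a_kI_k(n;N)+o(N^{k^2-1}),
\end{equation}
uniformly in $n$.

The short intervals are the fibres of the map $g\mapsto g/x^n\in G_{N+1}$. Apply Parseval's identity on $G_{N+1}$, and sort the nontrivial characters by conductor. This gives
\[
\operatorname{Var}_k(n,h)=q^{h+1}\sum_{N'=0}^N(q-1)q^{N'-N-1}\big\langle\big|[s^n]\Lambda_\chi(s)^k\big|^2\big\rangle_{N'}.
\]
The weights decay geometrically as $N'$ decreases from $N$, and their sum tends to $1$. The theorem now follows from \eqref{eq:gamma}, \eqref{eq:coef} and the continuity of $\gamma_k$.
\end{proof}

\end{document}
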